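\documentclass[a4paper, 11pt]{amsart}
\usepackage{amssymb, amsthm, amsmath}
\usepackage{enumerate}
\usepackage{stmaryrd}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{question}[equation]{Open Question}
\newtheorem{introthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\FP}{\operatorname{FP}}
\newcommand{\PFP}{\operatorname{PFP}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
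\newcommand{\C}{\mathbb{C}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\ps}[1]{\llbracket #1 \rrbracket}
\newcommand{\ls}[1]{(\!( #1 )\!)}

\begin{document}

\title[Higher finiteness properties for semisimple groups]{Higher Finiteness Properties for \\ Semisimple Groups over Local Function Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the profinite group $\SL_d(\F_q\ps{t})$ has type $\FP_\infty$, and indeed type $\PFP_\infty$. The same holds for the compact open subgroups of every simply connected semisimple group over $\F_q\ls{t}$ that splits over an unramified extension, with the possible exception of type $G_2$ in characteristics $2$ and $3$. This is a counterpart in positive characteristic of Lazard's finiteness theorem for $p$-adic analytic groups. We also bound the cohomology independently of the degree of the residue field, and deduce that for $d\geq 3$ the profinite completion of $\SL_d(\F_q[t])$ has type $\PFP_\infty$ over $\Z_p$.
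\end{abstract}

\maketitle

\section*{Introduction}
\subsection*{Motivation}

A profinite group $K$ has type $\FP_n$ over a profinite ring $R$ when the trivial $R\ps{K}$-module $R$ has a projective resolution that is finitely generated up to degree $n$. Corob Cook and Vannacci \cite{CV} introduced the stronger condition $\PFP_n$, in which these terms must be generated with positive probability by finitely many random elements. They related the cases $n=1,2$ to random generators and relations of $K$, and gave a cohomological test valid for all $n$. Further examples were constructed in \cite{CKV}. It is natural to ask where the profinite groups that come from arithmetic lie in this hierarchy.

The basic such groups are the compact open subgroups of semisimple groups over non-archimedean local fields. In characteristic zero they are $p$-adic analytic, so they have type $\FP_\infty$ by Lazard's work \cite{Lazard} (see also \cite{SW}), and type $\PFP_\infty$ follows easily.

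In characteristic $p$ the known results concern degrees one and two. For finite generation see Lubotzky--Shalev \cite{LS} and Barnea--Larsen \cite{BL}. Capdeboscq, Lubotzky and R\'emy \cite{CLR} found presentations of bounded size for most Chevalley groups over $\F_q\ps{t}$, and Ershov \cite{Ershov} proved that the norm one groups of most division algebras over $\F_q\ls{t}$ are finitely presented. As far as we know, none of these groups has been shown to have type $\FP_3$.

Lazard's method is not available here. Every open subgroup of $\SL_2(\F_p\ps{t})$ contains an infinite elementary abelian group, so it has infinite cohomological dimension and its completed group algebra is not Noetherian. Nor can one simply complete a resolution for a dense arithmetic subgroup, since isotropic arithmetic groups over function fields never have type $\FP_\infty$ \cite{BW}. We show that Lazard's finiteness theorem holds nevertheless.

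\subsection*{Main results}

Throughout, $q=p^f$ and $k=\overline{\F}_p$. \emph{If $p\leq 3$, we assume that our algebraic groups have no factor of type $G_2$.} This restriction comes only from a quoted result, Theorem \ref{thm:quoted}(i). Finiteness properties are over $\hat{\Z}$ unless another ring is named.

\begin{introthm}\label{thm:A}
Let $H$ be a simply connected semisimple group over $\F_q\ls{t}$ that splits over an unramified extension. Then every compact open subgroup $U$ of $H(\F_q\ls{t})$ has type $\PFP_\infty$. In particular $U$ has type $\FP_\infty$, and $H^n(U,S)$ is finite for every $n$ and every finite $U$-module $S$.
\end{introthm}

This covers the Chevalley groups over $\F_q\ps{t}$, their congruence subgroups and Sylow pro-$p$ subgroups, and $\SL_1(\Delta)$ for every central division algebra $\Delta$ over $\F_q\ls{t}$. We do not treat groups that need a ramified extension to split.

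For groups defined over $\F_q$ the proof gives bounds that do not depend on $f$.

\begin{introthm}\label{thm:B}
Let $H$ be an absolutely simple, simply connected group over $\F_q$, and let $K=H(\F_q\ps{t})$.
\begin{enumerate}[(i)]
\item There is a constant $C$, depending only on $n$, $p$ and the root system, such that $\dim_k H^n(K,M)\leq C$ for every irreducible discrete $kK$-module $M$.
\item $H^n(K,\F_p)=0$ for $0<n<f(p-1)/p$.
\end{enumerate}
\end{introthm}

For the finite group $H(\F_q)$, a bound as in (i), which is also independent of $p$, was proved in \cite{BNPPSS}, and vanishing as in (ii) goes back to Quillen \cite{Quillen}. Part (ii) is an unstable counterpart of Hesselholt's results \cite{Hesselholt} on the tower of $K$-groups of the rings $\F_q[t]/(t^m)$. These uniform statements let us pass to global fields.

\begin{introthm}\label{thm:C}
Let $H$ be as in Theorem \ref{thm:B}, and let $\mathcal{O}$ be a ring of $S$-integers in a global function field containing $\F_q$. Then $H(\hat{\mathcal{O}})$ has type $\PFP_\infty$ over $\Z_p$. In particular, so does the profinite completion of $\SL_d(\F_q[t])$ for $d\geq 3$.
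\end{introthm}

The abstract group $\SL_d(\F_q[t])$ does not even have type $\FP_{d-1}$ \cite{BW}. The ring $\Z_p$ cannot in general be replaced by $\hat{\Z}$ (Example \ref{ex:adelic}).

We outline the proof for a split group $G$. Lang's theorem expresses the cohomology of $G(\F_q\ps{t})$ as rational cohomology of the arc group of $G$, with coefficients in its own coordinate ring. We filter that ring, and show by comparing weights that only finitely many layers contribute in each degree. For finite groups of Lie type this is the method of Bendel, Nakano and Pillen \cite{BNP}, developed further in \cite{BNPPSS}. The filtration we need is the Peter--Weyl filtration of Feigin, Khoroshkin and Makedonskyi \cite{FKM}. In Section \ref{sec:PW} we transfer it to characteristic $p$, using a theorem of Bianchi, Macedo and Moura \cite{BMM}.

The new difficulty is that the layers are infinite-dimensional: they are families of modules, parametrised by divisors on the formal disc. We resolve it in Sections \ref{sec:twist} and \ref{sec:constant}. Changes of the coordinate $t$ show that a divisor can contribute only if the set of its points is stable under Frobenius. This forces the divisor to lie at the origin, so each layer contributes a space of finite dimension.

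Theorems \ref{thm:B} and \ref{thm:C} are proved in Section \ref{sec:uniform}, and the proof of Theorem \ref{thm:A} is completed in Section \ref{sec:inner}. Section \ref{sec:examples} contains examples and questions.

\section{Preliminaries and notation}

\subsection{A criterion for type \texorpdfstring{$\PFP_\infty$}{PFP-infinity}}

Cohomology of profinite groups is always continuous.

\begin{thm}[{\cite[Theorem 3]{CV}}]\label{thm:CV}
Let $R$ be $\hat{\Z}$ or $\Z_p$. A profinite group $K$ has type $\PFP_n$ over $R$ if and only if, for each $m\leq n$, the sum of $|H^m(K,S)|-1$ over the irreducible $R\ps{K}$-modules $S$ of order $N$ is bounded by a polynomial in $N$.
\end{thm}

\begin{lem}\label{lem:criterion}
Let $K$ be virtually pro-$p$, and suppose that $\dim H^n(K,M)<\infty$ for all $n$ and all irreducible discrete $kK$-modules $M$. Let $U$ be a profinite group commensurable with $K$. Then $H^n(U,S)$ is finite for all $n$ and all finite $U$-modules $S$, and $U$ has type $\PFP_\infty$.
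\end{lem}
\begin{proof}
By extension of scalars and the long exact sequence, $H^n(K,S)$ is finite for all finite $\F_pK$-modules $S$. This passes to open subgroups by Shapiro's lemma, and then to $U$ by the Lyndon--Hochschild--Serre spectral sequence. Let $U_0$ be an open normal pro-$p$ subgroup of $U$. If $|S|$ is prime to $p$, then $H^n(U,S)=H^n(U/U_0,S^{U_0})$. The first assertion follows.

Moreover, an irreducible $S$ with non-zero cohomology in some positive degree is a $U/U_0$-module of characteristic dividing $p|U:U_0|$. There are finitely many of these. In degree zero only trivial modules contribute. So Theorem \ref{thm:CV} applies.
\end{proof}

\subsection{Rational and pseudocompact modules}

Let $\bH$ be an affine group scheme over $k$. The dual $D(\bH)=k[\bH]^*$ of its coordinate ring is a pseudocompact algebra in the sense of \cite{Brumer}. Its pseudocompact modules are the inverse limits of finite-dimensional rational $\bH$-modules, and the continuous dual $X\mapsto X^\vee$ is an anti-equivalence between these and all rational modules. Inverse limits of pseudocompact modules are exact, and Nakayama's lemma holds for them. \emph{Tensor products and $\Tor$ groups of pseudocompact objects are always completed, and ideals are closed.}

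Put $H_n(\bH,X)=H^n(\bH,X^\vee)^*$. If $Y$ is made into a right module by inversion, then
\begin{equation}\label{eq:tor}
H_n(\bH,X\otimes Y)=\Tor_n^{D(\bH)}(Y,X).
\end{equation}
Indeed, both sides are derived functors in $X$ of the same functor, since tensoring an injective rational module with any rational module gives an injective one. Rational cohomology commutes with direct limits, so the results we quote from \cite{Jantzen} extend to inverse limits of algebraic groups.

If $A$ is a power series ring over $k$, then $D(\bH)\otimes A=\Hom_k(k[\bH],A)$. This algebra contains $\bH(A)$. Every automorphism of the $A$-group scheme $\bH_A$ induces a continuous $A$-algebra automorphism of it.

\subsection{The arc group}

Let $G$ be a simple, simply connected Chevalley group over $k$, with maximal torus $T$ and Borel subgroup $B\supseteq T$. Write $\alpha_a$ for the simple roots, $\omega_a$ for the fundamental weights and $x_\alpha$ for the root homomorphisms, and put $\lambda(a)=\langle\lambda,\alpha_a^\vee\rangle$. Let $\iota$ be the involutive anti-automorphism of $G$ fixing $T$ pointwise \cite[II.1.16]{Jantzen}, and put $\vartheta(g)=\iota(g)^{-1}$.

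We use the Weyl-invariant Euclidean norm for which the long roots have length $2$. Pairing with the highest root shows that $|\lambda|\geq 1$ for every dominant $\lambda\neq0$. For a module $M$, let $\|M\|$ be the supremum of the norms of its $T$-weights.

The \emph{arc group} $\bK$ is given by $\bK(R)=G(R\ps{t})$. It is the inverse limit of the smooth connected groups $\bK_m$, where $\bK_m(R)=G(R[t]/(t^m))$. Since $G$ is simply connected, $\bK_m(k)$ is generated by the elements $x_\alpha(zt^r)$ with $z\in k$. We regard $G$ both as a subgroup and as a quotient of $\bK$, and write $\bI\subseteq \bK$ for the preimage of $B$.

Put $D=D(\bK)$. Rescaling $t$ gives a grading of $k[\bK]$, and $D$ is the product of its graded pieces. For each weight $\mu$, let $e_\mu\in D(T)\subseteq D$ be the idempotent that projects onto the $\mu$-weight space. Define elements of $D$ by the expansions
\[
x_\alpha(zt^r)=\sum_{m\geq0} X_{\alpha,r}^{(m)}z^m,\qquad \alpha_a^\vee(1+zt)=\sum_{r\geq0}\Lambda_{a,r}z^r\qquad(z\in k).
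\]
Then $X_{\alpha,r}^{(m)}$ adds $m\alpha$ to weights, and $\Lambda_{a,r}$ has degree $r$. All these definitions also make sense over $\C$.

Let $\Fr$ be the endomorphism of $\bK$ induced by $\sum r_it^i\mapsto\sum r_i^pt^i$.

\begin{lem}\label{lem:weights}
Let $\bH$ be $\bK$ or $\bI$, let $\bN$ be the kernel of $\Fr$ on $\bH$, and let $V$ be a rational $\bH$-module. Then $\|H^b(\bN,V)\|\leq\|V\|+pb$.
\end{lem}
\begin{proof}
By taking direct limits we may replace $\bH$ by its image in some $\bK_m$. The weights of its Lie algebra $\mathfrak h$ are roots or zero. Filter the Hochschild complex by the powers of the augmentation ideal of $k[\bN]$, as in \cite[I.9.13--9.16]{Jantzen}. For odd $p$, this shows that each weight of $H^b(\bN,V)$ is a weight of $V\otimes S^i(\mathfrak h^*)^{(1)}\otimes\bigwedge^j\mathfrak h^*$ with $2i+j=b$, and $2pi+2j\leq pb$. For $p=2$, each weight is a weight of $V\otimes S^b(\mathfrak h^*)$.
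\end{proof}

\subsection{Local Weyl modules}

The hyperalgebra of the current algebra $\mathfrak g[t]$ is obtained by base change from Garland's integral form \cite{Garland}. It maps to $D$: the divided powers of the root vectors go to the $X_{\alpha,r}^{(m)}$, and Garland's imaginary root elements go to $\pm\Lambda_{a,r}$. We use the same symbols for them.

For $\lambda$ dominant, the \emph{local Weyl module} $W_k(\lambda)$ is the graded module for the hyperalgebra generated by a vector $v$ of weight $\lambda$ and degree zero, subject to
\[
X_{\alpha,r}^{(m)}v=0\ \ (m>0),\qquad \Lambda_{a,r}v=0\ \ (r>0),\qquad X_{-\alpha,0}^{(m)}v=0\ \ (m>\langle\lambda,\alpha^\vee\rangle)
\]
for all positive roots $\alpha$ and all $a$. It has finite dimension. Over $\C$ these modules go back to \cite{CP}. Let $w_\lambda(z)$ be the Hilbert series of $W_\C(\lambda)$, and put $d_\lambda=w_\lambda(1)$.

Let $A_\lambda$ be the power series ring in variables $\Lambda_{a,r}$ of degree $r$, for $1\leq r\leq\lambda(a)$. Write $\mathfrak m_\lambda$ for its maximal ideal and $a_\lambda(z)$ for its Hilbert series. We need three facts from the literature.

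\begin{thm}\label{thm:quoted}\quad
\begin{enumerate}[(i)]
\item The Hilbert series of $W_k(\lambda)$ is $w_\lambda(z)$.
\item $d_\lambda=\prod_a d_{\omega_a}^{\lambda(a)}$.
\item As a graded $G\times G$-module, $\C[\bK]$ is the direct sum, over all dominant $\lambda$, of the continuous duals of $W_\C(\lambda)\otimes A_\lambda\otimes W_\C(\lambda)$. Here $(g,h)$ acts as $g\otimes1\otimes\vartheta(h)$.
\end{enumerate}
\end{thm}

Part (i) is due to Bianchi, Macedo and Moura \cite[Theorem 1.5.2]{BMM}. Part (ii) is proved in \cite{CL,FL,Naoi}, and is equivalent to the freeness of the complex global Weyl modules over their highest weight algebras. Given this, (iii) is the character form of the Peter--Weyl theorem of \cite{FKM}, or equivalently of the reciprocity theorem of Chari and Ion \cite{CI}.

\section{The Peter--Weyl filtration in characteristic \texorpdfstring{$p$}{p}}\label{sec:PW}

\subsection{The layers}

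Choose a total order $\preceq$ on the dominant weights such that $|\mu|<|\lambda|$ implies $\mu\prec\lambda$. Let $\Pi_\lambda$ be the set of Weyl conjugates of the dominant weights $\mu\preceq\lambda$. Let $D_\lambda$ be the quotient of $D$ by the ideal generated by all $e_\mu$ with $\mu\notin\Pi_\lambda$. The $D_\lambda$-modules are then the modules with weights in $\Pi_\lambda$, and $D=\varprojlim D_\lambda$. Put
\[
\W_\lambda=D_\lambda e_\lambda,\qquad J_\lambda=D_\lambda e_\lambda D_\lambda .
\]
Weyl conjugate weights have conjugate idempotents. So $D_\lambda/J_\lambda=D_\mu$ if $\mu$ is the predecessor of $\lambda$, while $J_0=D_0=k$.

\begin{thm}\label{thm:PW}
We have $e_\lambda D_\lambda e_\lambda\cong A_\lambda$, and $\W_\lambda$ is a free $A_\lambda$-module of rank $d_\lambda$. The map
\[
\W_\lambda\otimes_{A_\lambda}\W_\lambda\to J_\lambda,\qquad w\otimes w'\mapsto w\,\iota(w'),
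\]
is bijective. Under it, the operator $d\mapsto gdh^{-1}$ corresponds to $g\otimes\vartheta(h)$.
\end{thm}
\begin{proof}
Write $e=e_\lambda$. We first bound $J_\lambda$ from above. If $\alpha>0$ and $m>0$ then $|\lambda+m\alpha|>|\lambda|$. Hence, in $D_\lambda$, we have $u^+e=e$ and $eu^-=e$ for $u^\pm$ in the upper and lower unipotent subgroups of $\bK(k)$. The big cell is dense in each $\bK_m$, so its points span a dense subspace of $D$. It follows that the weights of $\W_\lambda$ are at most $\lambda$ in the dominance order, and that $eD_\lambda e$ is the closed span of $T(k\ps{t})e$. The elements $1+zt$ generate a dense subgroup of $1+tk\ps{t}$, so $eD_\lambda e$ is topologically generated by the commuting elements $\Lambda_{a,r}e$.

The Gauss decomposition in $\SL_2$ gives
\[
e\,x_{\alpha_a}(t)\,x_{-\alpha_a}(z)\,e=\alpha_a^\vee(1+zt)\,e .
\]
The left side has degree at most $\lambda(a)$ in $z$, because $|\lambda-m\alpha_a|>|\lambda|$ for $m>\lambda(a)$. So $\Lambda_{a,r}e=0$ for $r>\lambda(a)$, and we get a surjection $A_\lambda\to eD_\lambda e$.

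Put $\overline{W}_\lambda=\W_\lambda/\W_\lambda\mathfrak m_\lambda$. The image of $e$ satisfies the defining relations of $W_k(\lambda)$. It generates each finite-dimensional quotient of $\overline W_\lambda$ under the $X_{\alpha,r}^{(m)}$, since root elements generate each $\bK_m(k)$. So $\overline W_\lambda$ is a graded quotient of $W_k(\lambda)$. By Theorem \ref{thm:quoted}(i) and Nakayama's lemma, $\W_\lambda$ is a quotient of a graded free $A_\lambda$-module $E$ with Hilbert series $w_\lambda a_\lambda$. Now $\iota$ fixes $eD_\lambda e$ pointwise and exchanges $D_\lambda e$ with $eD_\lambda$. We therefore have graded surjections
\begin{equation}\label{eq:surj}
E\otimes_{A_\lambda}E\to\W_\lambda\otimes_{A_\lambda}\W_\lambda\to J_\lambda .
\end{equation}
In particular the Hilbert series of $J_\lambda$ is at most $w_\lambda^2a_\lambda$, coefficient by coefficient.

The same argument applies over $\C$. There it bounds the multiplicities of the graded $G\times G$-module $J_\lambda$ by those of $W_\C(\lambda)\otimes A_\lambda\otimes W_\C(\lambda)$. Each graded piece of $\C[\bK]$ is the tensor product of $\C[G]$ with a finite-dimensional module, so it has finite multiplicities. Theorem \ref{thm:quoted}(iii) therefore forces equality for each $\lambda$. Thus, over $\C$, the Hilbert series of $D_\lambda$ is $\sum_{\mu\preceq\lambda}w_\mu^2a_\mu$.

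Finally we compare the two fields. Over any field, $D_\lambda^\vee$ is the largest submodule of the right regular representation whose weights lie in $\Pi_\lambda$. Take this submodule over $\mathbb Q$, and let $L$ be its intersection with $\Z[\bK]$. Then $L$ is a graded subcomodule and $\Z[\bK]/L$ is torsion-free. Also $L$ is free abelian, since $\Z[\bK]$ embeds in the coordinate ring of the big cell, which is free abelian. So $L\otimes k$ embeds in the space $D_\lambda^\vee$ over $k$. The Hilbert series of that space is therefore at least $\sum_{\mu\preceq\lambda}w_\mu^2a_\mu$.

Hence the composite \eqref{eq:surj} is bijective. It follows that $E\to\W_\lambda$ is bijective, and so is $A_\lambda\to eD_\lambda e$. The last assertion is immediate from the definition of $\vartheta$.
\end{proof}

The next result follows by the usual argument for highest weight categories \cite{CPS}.

\begin{cor}\label{cor:homology}
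Let $Y$ be a pseudocompact $D$-module with $\|Y\|<\infty$.
\begin{enumerate}[(i)]
\item If $Y$ is finitely generated over a commutative Noetherian $k$-algebra $A'$ acting by endomorphisms, then so is $H_n(\bK,\W_\lambda\otimes Y)$.
\item If $\|Y\|<|\lambda|$, then $H_n(\bK,\W_\lambda\otimes Y)=0$ for all $n$.
\item $H_n(\bK,k)=0$ for $n>0$.
\end{enumerate}
\end{cor}
\begin{proof}
Let $\mu$ be the predecessor of $\nu$. By Theorem \ref{thm:PW}, $J_\nu\cong(D_\nu e_\nu)^{d_\nu}$ as a left module. So
\begin{equation}\label{eq:res}
0\to J_\nu\to D_\nu\to D_\mu\to0
\end{equation}
is a resolution of $D_\mu$ by finitely generated projective $D_\nu$-modules. If $Y$ is a right $D_\mu$-module then $Ye_\nu=0$, so $\Tor_n^{D_\nu}(Y,D_\mu)=0$ for $n>0$. Hence projective $D_\mu$-resolutions compute $\Tor^{D_\nu}(Y,-)$, and $\Tor_n^{D_\nu}(Y,X)=\Tor_n^{D_\mu}(Y,X)$ for all $D_\mu$-modules $X$. The bar complex over $D$ is the inverse limit of the bar complexes over the $D_\nu$. So \eqref{eq:tor} gives
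\[
H_n(\bK,\W_\lambda\otimes Y)=\Tor_n^{D_\mu}(Y,\W_\lambda)
\]
whenever $\lambda\preceq\mu$ and $Y$ is a right $D_\mu$-module.

The module $\W_\lambda$ is cyclic and projective over $D_\lambda$. By \eqref{eq:res} and induction, it has a finite resolution by finitely generated projective $D_\mu$-modules. This proves (i). In (ii) we may take $\mu=\lambda$, and then $Ye_\lambda=0$. In (iii) take $\mu=\lambda=0$.
\end{proof}

\subsection{Divisors}\label{sec:divisors}

Write $\lambda=\omega_{a(1)}+\cdots+\omega_{a(s)}$, and put $P=k\ps{x_1,\ldots,x_s}$. We identify $A_\lambda$ with a subring of $P$ by
\[
\sum_r\Lambda_{a,r}z^r=\prod_{j:\,a(j)=a}(1+zx_j).
\]
Then $P$ is finite over $A_\lambda$, and the polynomial
\[
Q_\lambda(t)=(t-x_1)\cdots(t-x_s)
\]
has coefficients in $A_\lambda$. We think of $\W_\lambda$ as a family of modules attached to the divisor $Q_\lambda=0$. The following lemma, which is standard in characteristic zero, makes this precise.

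Fix $c\geq2$ such that all the modules $\overline W_{\omega_a}$ factor through $\bK_c$. Put
\[
\V_\lambda=\overline W_{\omega_{a(1)}}\otimes\cdots\otimes\overline W_{\omega_{a(s)}}\otimes P,
\]
and let $g(t)$ act on it as $g(t+x_1)\otimes\cdots\otimes g(t+x_s)$. This formula makes sense for $g\in G(R\ps t)$ whenever $R$ is a $P$-algebra in which the $x_j$ are nilpotent. So $\V_\lambda$ is a pseudocompact $D\otimes P$-module. \emph{The action of $g$ depends only on $g$ modulo $Q_\lambda^c$.} The tensor product $v$ of the highest weight generators satisfies
\begin{equation}\label{eq:torus}
\alpha_a^\vee(u(t))\,v=\prod_{j:\,a(j)=a}u(x_j)\cdot v .
\end{equation}

\begin{lem}\label{lem:embed}
There is an embedding of $D\otimes A_\lambda$-modules $\W_\lambda\to\V_\lambda$ sending $e_\lambda$ to $v$.
\end{lem}
\begin{proof}
The weights of $\V_\lambda$ are at most $\lambda$ and form a Weyl-invariant set, so they lie in $\Pi_\lambda$. Thus the map exists, and it is $A_\lambda$-linear by \eqref{eq:torus}.

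Let $F$ be the field of fractions of $P$, and let $V\subseteq\V_\lambda\otimes_PF$ be the $F$-span of the image. It is stable under $x_\alpha(b)$ for all $b\in P[t]$. The action of $x_\alpha(yb)$ is polynomial in the scalar $y$, so $V$ is stable under $x_\alpha(b)$ for all $b\in F[t]$. By the Chinese remainder theorem we may prescribe $b$ independently modulo the polynomials $(t-x_j)^c$. So $V$ is stable under the root elements acting on any one tensor factor. As $v\in V$, we get $V=\V_\lambda\otimes_PF$.

By Theorems \ref{thm:quoted}(ii) and \ref{thm:PW}, the free $P$-modules $\W_\lambda\otimes_{A_\lambda}P$ and $\V_\lambda$ have the same rank. The map between them is surjective over $F$, so it is injective.
\end{proof}

\section{Weyl modules and Frobenius twists}\label{sec:twist}

A \emph{twist} is an endomorphism $\sigma=\gamma\circ\Fr$ of $\bK$, where $\gamma$ is an automorphism of $G$ normalising $T$. We write $X^\sigma$ for the pullback of a module $X$ along $\sigma$. This operation multiplies the norms of weights by $p$.

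\begin{defn}
For a twist $\sigma$, dominant weights $\lambda$ and $\lambda'$, and a finite-dimensional rational $G$-module $M$, put
\[
N_n^\sigma(\lambda,M,\lambda')=H_n(\bK,\W_\lambda\otimes M\otimes\W_{\lambda'}^\sigma).
\]
This is a module over $A_\lambda\otimes A_{\lambda'}$.
\end{defn}

In this section we fix these data, and abbreviate this module to $N_n$.

\begin{prop}\label{prop:bounds}
The module $N_n$ is finitely generated over $A_{\lambda'}$. If $N_n\neq0$, then
\begin{equation}\label{eq:bound}
p|\lambda'|\leq|\lambda|+\|M\|+pn .
\end{equation}
\end{prop}
\begin{proof}
The first assertion is Corollary \ref{cor:homology}(i). For the second, let $\bN=\ker\sigma=\ker\Fr$, and identify $\bK/\bN$ with $\bK$ through $\sigma$. The Lyndon--Hochschild--Serre spectral sequence \cite[I.6.6]{Jantzen} converging to $N_{a+b}^\vee$ has
\[
E_2^{ab}=H^a(\bK,\W_{\lambda'}^\vee\otimes Z^b),\qquad\text{where }(Z^b)^\sigma=H^b(\bN,\W_\lambda^\vee\otimes M^*).
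\]
By Lemma \ref{lem:weights}, $p\|Z^b\|\leq|\lambda|+\|M\|+pb$. If \eqref{eq:bound} fails, then $\|Z^b\|<|\lambda'|$ for $b\leq n$. For these $b$ we get $E_2^{ab}=0$ from Corollary \ref{cor:homology}(ii), and so $N_n=0$.
\end{proof}

The next proposition is the key step. For a fixed divisor $Q_{\lambda'}=0$, finite generation leaves only finitely many possibilities for the divisor $Q_\lambda=0$ in the support of $N_n$. So none of its points can be moved along a family of symmetries of $N_n$.

\begin{prop}\label{prop:rigid}
Let $\Omega\supseteq k$ be an algebraically closed field. Let $\xi:A_\lambda\otimes A_{\lambda'}\to\Omega$ be a $k$-algebra homomorphism that vanishes on the annihilator of $N_n$. If $z\in\Omega$ is a root of $\xi(Q_\lambda)$, then either $z=0$ or $z^p$ is a root of $\xi(Q_{\lambda'})$.
\end{prop}
\begin{proof}
Write $A=A_\lambda$, $A'=A_{\lambda'}$, $Q'=Q_{\lambda'}$ and $Y=M\otimes\W_{\lambda'}^\sigma$. Let $\mathfrak a\subseteq A\otimes A'$ be the annihilator of $N_n$. Tensoring a projective resolution of $\W_\lambda$ with $A'$, we obtain from \eqref{eq:tor} that
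\begin{equation}\label{eq:basechange}
N_n=\Tor_n^{D\otimes A'}(Y,\W_\lambda\otimes A').
\end{equation}

For $y\in k$ put
\[
\phi_y(t)=t+y\,t^c\,Q'(t^p)^c\in A'[t].
\]
As $c\geq2$, the substitution $g(t)\mapsto g(\phi_y(t))$ is an automorphism of the group scheme $\bK_{A'}$. It induces an $A'$-algebra automorphism of $D\otimes A'$, also denoted $\phi_y$. We examine its effect on the two arguments in \eqref{eq:basechange}.

First, $d$ and $\phi_y(d)$ act in the same way on $Y$ for every $d\in D\otimes A'$. By Lemma \ref{lem:embed}, it is enough to check this on $M\otimes\V_{\lambda'}^\sigma$. Raising the coefficients of $\phi_y$ to the $p$th power gives the polynomial
\[
\psi_y(t)=t+y^p\,t^c\,Q'(t)^{pc},
\]
and $\Fr(g\circ\phi_y)=\Fr(g)\circ\psi_y$. Hence $\sigma(g\circ\phi_y)\equiv\sigma(g)$ modulo $(Q')^c$, so these two elements act in the same way on $\V_{\lambda'}$. Also $g\circ\phi_y\equiv g$ modulo $t$, so those two act in the same way on $M$.

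Second, $\phi_y$ fixes $T$ pointwise, and so fixes every $e_\mu$. It therefore acts on $D_\lambda\otimes A'$, on the left ideal $\W_\lambda\otimes A'$, and on the ring $A\otimes A'=e_\lambda(D_\lambda\otimes A')e_\lambda$. It sends $\alpha_a^\vee(1+zt)$ to $\alpha_a^\vee(1+z\phi_y(t))$ for all $z\in k$. By \eqref{eq:torus}, its action on $A\otimes A'$ is thus the restriction of the $A'$-automorphism $x_j\mapsto\phi_y(x_j)$ of $A'\ps{x_1,\ldots,x_s}$.

By functoriality of \eqref{eq:basechange}, $\phi_y$ induces a bijection of $N_n$ that is semilinear for this action on $A\otimes A'$. So $\phi_y(\mathfrak a)=\mathfrak a$, and $\phi_y$ acts on the $A'$-algebra
\[
R=A'\ps{x_1,\ldots,x_s}\big/\mathfrak a\,A'\ps{x_1,\ldots,x_s}.
\]
The ring $(A\otimes A')/\mathfrak a$ embeds in $\End_{A'}(N_n)$, so it is finite over $A'$ by Proposition \ref{prop:bounds}. Hence $R$ is finite over $A'$, and $\xi|_{A'}$ has only finitely many extensions $R\to\Omega$.

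By integrality, $\xi$ extends to a homomorphism $\tilde\xi:R\to\Omega$, and $z=\tilde\xi(x_j)$ for some $j$. Each $\tilde\xi\circ\phi_y$ extends $\xi|_{A'}$, and sends $x_j$ to
\[
z+y\,z^c\,\xi(Q')(z^p)^c .
\]
These elements form a finite set as $y$ runs over the infinite field $k$. Therefore $z^c\,\xi(Q')(z^p)^c=0$.
\end{proof}

For the uniform bounds we need two more observations. We call $M$ \emph{restricted} if it is simple and its highest weight $\mu$ satisfies $\mu(a)<p$ for all $a$.

\begin{lem}\label{lem:low}\quad
\begin{enumerate}[(i)]
\item If $\lambda'=0$, $M=k$ and $N_n\neq0$, then $\lambda=0$, $n=0$ and $N_n=k$.
\item If $M$ is restricted and $N_0\neq0$, then either $|\lambda|>|\lambda'|$, or $\lambda=\lambda'=0$ and $M=k$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (i) follows from Corollary \ref{cor:homology}(ii) and (iii).

In (ii), some non-zero quotient $V$ of $\W_\lambda$ is a submodule of $M^*\otimes(\W_{\lambda'}^\vee)^\sigma$. The module $M^*$ is simple for $\ker\sigma$ \cite[II.3.15]{Jantzen}, which acts trivially on the second factor. So $V=M^*\otimes Z^\sigma$ for a non-zero submodule $Z$ of $\W_{\lambda'}^\vee$. Since $\W_{\lambda'}$ is generated in weight $\lambda'$, the module $Z$ has $-\lambda'$ as a weight. Hence $V$ has a weight $\mu+p\lambda''$, where $\mu$ is the highest weight of $M^*$ and $\lambda''$ is dominant with $|\lambda''|=|\lambda'|$. Dominant weights have non-negative inner products, so $|\lambda|^2\geq|\mu|^2+p^2|\lambda'|^2$. The result follows.
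\end{proof}

\section{Groups over \texorpdfstring{$\F_q\ps{t}$}{Fq[[t]]}}\label{sec:constant}

\subsection{Cycles}

A \emph{cycle} $\mathcal C$ of length $f$ consists of a twist $\sigma_i$, a finite-dimensional $G$-module $M_i$, a dominant weight $\lambda_i$ and an integer $n_i\geq0$, for each $i\in\Z/f$. Put
\[
N(i)=N_{n_i}^{\sigma_i}(\lambda_i,M_i,\lambda_{i+1}),\qquad N(\mathcal C)=\bigotimes_iN(i),\qquad A=\bigotimes_iA_{\lambda_i}.
\]
The ring $A_{\lambda_i}$ acts on both $N(i)$ and $N(i-1)$, so $N(\mathcal C)$ is an $A\otimes A$-module. Regarding $A$ as an $A\otimes A$-module by multiplication, define
\[
\delta_n(\mathcal C)=\dim_k\Tor^{A\otimes A}_{n-\sum n_i}(A,N(\mathcal C)).
\]

\begin{prop}\label{prop:cycles}
The number $\delta_n(\mathcal C)$ is finite. If it is not zero, then $\sum n_i\leq n$ and
\begin{equation}\label{eq:max}
(p-1)\max_i|\lambda_i|\leq\max_i\|M_i\|+pn .
\end{equation}
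\end{prop}
\begin{proof}
For the second assertion, apply \eqref{eq:bound} to an index $i$ for which $|\lambda_{i+1}|$ is maximal.

By Proposition \ref{prop:bounds}, the $\Tor$ group is a finitely generated $A$-module. We show that it is supported at the maximal ideal. Let $\mathfrak p$ be a prime in its support, and let $\xi:A\to\Omega$ be a $k$-algebra homomorphism with kernel $\mathfrak p$ to an algebraically closed field. The composite $A\otimes A\to A\to\Omega$ vanishes on the annihilator of each $N(i)$.

Let $\Sigma\subseteq\Omega$ consist of $0$ and the roots of all the $\xi(Q_{\lambda_i})$. By Proposition \ref{prop:rigid}, the finite set $\Sigma$ is stable under $z\mapsto z^p$. So its elements are algebraic over $\F_p$, and $\Sigma\subseteq k$. Each variable $\Lambda$ of $A$ is mapped by $\xi$ to an elementary symmetric function of some of these roots. Thus $\xi(\Lambda)\in k$, and $\Lambda-\xi(\Lambda)\in\mathfrak p$. This element would be a unit if $\xi(\Lambda)$ were non-zero. So $\mathfrak p$ contains all the variables, as required.
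\end{proof}

\subsection{Lang's theorem}\label{sec:lang}

Let $H$ be a form of $G$ over $\F_q$, and let $K=H(\F_q\ps t)$. Then $K$ is the group of fixed points of $\tau\Fr^f$ on $\bK(k)$, for a graph automorphism $\tau$. Put $\rho_i=\Fr$ for $0\leq i<f-1$ and $\rho_{f-1}=\tau\Fr$. Define an endomorphism $\rho$ of $\bK^f$ by
\[
\rho(g)_{i+1}=\rho_i(g_i)\qquad(i\in\Z/f).
\]
Projection to the coordinate $i=0$ identifies the fixed points of $\rho$ with $K$.

The kernel of $K\to H(\F_q)$ is pro-$p$, so it acts trivially on every irreducible discrete $kK$-module. By Steinberg's restriction and tensor product theorems \cite[\S13]{Steinberg}, \cite[II.3.17]{Jantzen}, these modules are the restrictions to $K$ of the $G^f$-modules $M=M_0\otimes\cdots\otimes M_{f-1}$ with all $M_i$ restricted.

\begin{prop}\label{prop:lang}
For such a module $M$ we have
\[
\dim H^n(K,M^*)\leq\sum_{\mathcal C}\delta_n(\mathcal C),
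\]
where $\mathcal C$ runs over the cycles with the given modules $M_i$ and the twists $\sigma_i=\vartheta\rho_i$.
\end{prop}
\begin{proof}
By Lang's theorem \cite[\S10]{Steinberg}, the map $g\mapsto g\rho(g)^{-1}$ identifies the quotient of $\bK_m^f$ by its finite group of fixed points with the variety $\bK_m^f$. Left translation by $g$ becomes $x\mapsto gx\rho(g)^{-1}$. Induction from a finite subgroup is exact \cite[I.5.13]{Jantzen}. Applying Shapiro's lemma and the tensor identity, and letting $m\to\infty$, we get
\begin{equation}\label{eq:shapiro}
H^n(K,M^*)=H^n(\bK^f,M^*\otimes k[\bK^f]),
\end{equation}
with this twisted action on the coordinate ring.

By Section \ref{sec:PW}, $k[\bK^f]$ is the union of an ascending sequence of submodules whose successive quotients are the duals of the modules $\bigotimes_iJ_{\lambda_i}$. There is one of these for each tuple $(\lambda_i)$ of dominant weights. So the dimension of \eqref{eq:shapiro} is at most the sum, over all tuples, of $\dim H_n(\bK^f,X)$, where $X=M\otimes\bigotimes_iJ_{\lambda_i}$.

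Fix a tuple. The coordinate $g_i$ acts on $M_i$, on the left of $J_{\lambda_i}$, and through $\rho_i$ on the right of $J_{\lambda_{i+1}}$. By Theorem \ref{thm:PW},
\[
X=A\otimes_{A\otimes A}\widetilde X,\qquad\text{where}\quad\widetilde X=\bigotimes_i\bigl(\W_{\lambda_i}\otimes M_i\otimes\W_{\lambda_{i+1}}^{\sigma_i}\bigr)
\]
and $g_i$ acts on the $i$th bracket. The module $\widetilde X$ is free over $A\otimes A$. So the Koszul resolution of $A$ gives a resolution of $X$, and hence a spectral sequence
\[
E^2_{ab}=\Tor_a^{A\otimes A}\bigl(A,H_b(\bK^f,\widetilde X)\bigr)\Longrightarrow H_{a+b}(\bK^f,X).
\]
By the K\"unneth formula, $H_b(\bK^f,\widetilde X)$ is the direct sum of the $N(\mathcal C)$ over the choices of $(n_i)$ with $\sum n_i=b$.
\end{proof}

\begin{thm}\label{thm:constant}
The group $H(\F_q\ps t)$, and every profinite group commensurable with it, has type $\PFP_\infty$.
\end{thm}
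\begin{proof}
By Proposition \ref{prop:cycles}, the sum in Proposition \ref{prop:lang} has finitely many non-zero terms, and each of them is finite. Apply Lemma \ref{lem:criterion}.
\end{proof}

\section{Uniform bounds and adelic groups}\label{sec:uniform}

We keep the notation of Section \ref{sec:lang}.

\begin{proof}[Proof of Theorem \ref{thm:B}]
We may assume $n\geq1$. Let $\mathcal C$ be a cycle in Proposition \ref{prop:lang} with $\delta_n(\mathcal C)\neq0$.

We start with (ii), where all $M_i$ are trivial. Suppose that some $\lambda_i$ is zero. By Lemma \ref{lem:low}(i), all $\lambda_i$ and all $n_i$ are then zero, so $A=k$ and $\delta_n(\mathcal C)=0$. Hence $|\lambda_i|\geq1$ for every $i$. Adding the inequalities \eqref{eq:bound} round the cycle gives
\[
(p-1)f\leq(p-1)\sum_i|\lambda_i|\leq p\sum_in_i\leq pn .
\]
This proves (ii).

For (i), note that there are finitely many restricted modules. By \eqref{eq:max}, the $\lambda_i$ lie in a finite set depending only on $n$, $p$ and $G$. Let $r$ be its size. Call an index $i$ \emph{idle} if $\lambda_i=\lambda_{i+1}=0$ and $M_i=k$, and \emph{active} otherwise. By Lemma \ref{lem:low}:
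\begin{enumerate}[(a)]
\item if $i$ is idle, then $n_i=0$ and $N(i)=k$;
\item if $i$ is active and $n_i=0$, then $|\lambda_i|>|\lambda_{i+1}|$, so $i-1$ is active;
\item if $i$ is active and $M_i=k$, then $\lambda_{i+1}\neq0$, so $i+1$ is active.
\end{enumerate}
Moving backwards from an active index, (b) shows that we reach an index with $n_i>0$ in fewer than $r$ steps. There are at most $n$ such indices, so at most $nr$ indices are active.

For $f\leq nr$ there are only finitely many pairs $(K,M)$, and Proposition \ref{prop:cycles} deals with them. Suppose $f>nr$. Moving forwards from an active index, (c) shows that we reach an index with $M_i\neq k$ in fewer than $nr$ steps. The indices with $M_i\neq k$ are active, so there are at most $nr$ of them. Thus the active indices lie in a set of size at most $(nr)^2$ that is determined by $M$. So at most $(r(n+1))^{(nr)^2}$ cycles contribute to the sum.

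Since $\delta_n(\mathcal C)\neq0$ and $n\geq1$, some index is active. By (a), deleting the idle indices gives a cycle of length at most $nr$ with the same value of $\delta_n$. Only finitely many such cycles can arise, and $\delta_n$ is finite on each of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
We have $H(\hat{\mathcal O})=\prod_vK_v$ with $K_v=H(\F_{q_v}\ps t)$, and the number of places with $q_v\leq x$ is $O(x)$. An irreducible discrete module over $k$ is a tensor product $M=\bigotimes_vM_v$ of irreducible modules, almost all trivial. By the K\"unneth formula,
\[
H^n(H(\hat{\mathcal O}),M)=\bigoplus_{\sum n_v=n}\ \bigotimes_vH^{n_v}(K_v,M_v).
\]
In a non-zero summand, $n_v>0$ whenever $M_v$ is non-trivial. So there are at most $n$ non-trivial factors $M_v$. If $M_v$ is trivial and $n_v>0$, then $q_v\leq p^{2n}$ by Theorem \ref{thm:B}(ii). Hence the number of non-zero summands is bounded independently of $M$. Theorem \ref{thm:B}(i) now gives $\dim H^n(H(\hat{\mathcal O}),M)\leq C'$, with $C'$ independent of $M$.

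Let $S$ be an irreducible module over $\F_p$, of order $N$. Then $S\otimes k$ is a sum of at most $\dim S$ Galois conjugates of an irreducible module $M$, which determines $S$. So $|H^n(H(\hat{\mathcal O}),S)|\leq N^{C'}$. It remains to count the $S$ for which this group is non-zero.

For large $q_v$ the group $H(\F_{q_v})$ is quasisimple, has centre of bounded order, and contains an element of order $q_v-1$. Automorphisms of $S$ have order less than $N$. So $q_v=O(N)$ whenever $M_v$ is non-trivial. The group $H(\F_{q_v})$ has $q_v^{\operatorname{rank}G}$ irreducible modules over $k$, and at most $n$ of the $M_v$ are non-trivial. The number of possibilities for $S$ is therefore polynomial in $N$, and Theorem \ref{thm:CV} applies.

Finally, for $d\geq3$ the profinite completion of $\SL_d(\F_q[t])$ is $\SL_d(\hat{\mathcal O})$ with $\mathcal O=\F_q[t]$, by \cite{BMS}.
\end{proof}

\section{Inner forms}\label{sec:inner}

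Let $H$ be an absolutely simple, simply connected group over $\F_q\ls t$ that splits over an unramified extension. By Bruhat--Tits theory \cite[1.10]{Tits}, we can identify $H$ with $G$ over $k\ls t$ so that the Frobenius automorphism preserves $T$ and $\bI(k)$. It then has the form $\Ad(\omega)\tau\Fr^f$, where $\omega$ lies in the adjoint group and normalises both $T$ and $\bI$. Lang's theorem for the arc group of the adjoint torus lets us assume that $\omega=t^\mu\dot w$, with $\mu$ a coweight and $\dot w\in N_G(T)(k)$. The fixed points in $\bI(k)$ form a compact open subgroup $I$ of $H(\F_q\ls t)$.

Define $\rho_i$ and $\rho$ as in Section \ref{sec:lang}, but on $\bI$ and $\bI^f$, and with $\rho_{f-1}=\Ad(\omega)\tau\Fr$. The fixed points of $\rho$ are now $I$. Let $g\in\bI^f$ act on both $\bI^f$ and $\bK^f$ by $x\mapsto gx\rho(g)^{-1}$.

\begin{lem}\label{lem:iwahori}
$H^n(\bI^f,M^*\otimes k[\bK^f])$ is finite-dimensional for all $n$ and all finite-dimensional rational $\bI^f$-modules $M$.
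\end{lem}
\begin{proof}
The group $\bI^f$ is prosoluble and connected, so we may assume that $M=\bigotimes M_i$ is a character. The filtration argument of Proposition \ref{prop:lang} applies, with the modules $N_n$ replaced by
\[
N_n'=H_n(\bI,\W_\lambda\otimes M_i\otimes\W_{\lambda'}^\sigma),\qquad\sigma=\vartheta\rho_i:\bI\to\bK .
\]
The proof of Proposition \ref{prop:cycles} uses only Propositions \ref{prop:bounds} and \ref{prop:rigid}. So it suffices to prove these for $N_n'$, allowing an extra constant on the right of \eqref{eq:bound}.

As $\bK/\bI=G/B$, for a character $\nu$ of $B$ and a rational $\bK$-module $V$ there is a spectral sequence \cite[I.4.5, I.4.8]{Jantzen}
\begin{equation}\label{eq:induction}
H^a(\bK,V\otimes R^b\ind_B^G\nu)\Longrightarrow H^{a+b}(\bI,V\otimes\nu).
\end{equation}
The module $R^b\ind_B^G\nu$ has finite dimension. By the strong linkage principle \cite[II.6.13]{Jantzen}, its weights have norm at most $|\nu|+C_0$, with $C_0$ depending only on $G$.

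\emph{Finite generation.} By \eqref{eq:induction} and Corollary \ref{cor:homology}(i), $H_n(\bI,\W_\lambda\otimes Y)$ is finite-dimensional whenever $Y$ is. Now let $Y$ be free of finite rank over a power series ring $A'$ acting by endomorphisms, and let $x$ be one of the variables. Then $H_n(\bI,\W_\lambda\otimes Y)/x$ embeds in $H_n(\bI,\W_\lambda\otimes Y/xY)$. By Nakayama's lemma and induction on the number of variables, $H_n(\bI,\W_\lambda\otimes Y)$ is finitely generated over $A'$.

\emph{The inequality.} The map $\rho_i$ is $\Fr$ followed by an automorphism of $\bI$ that normalises $T$ and preserves norms. So the spectral sequence in Proposition \ref{prop:bounds} now has terms $H^a(\bI,(\W_{\lambda'}^\vee)^\vartheta\otimes Z^b)$, with the same bound on $\|Z^b\|$. The module $Z^b$ is a union of finite-dimensional submodules, whose composition factors are characters. By \eqref{eq:induction} and Corollary \ref{cor:homology}(ii), these terms vanish if $\|Z^b\|+C_0<|\lambda'|$. This gives \eqref{eq:bound} with $pC_0$ added on the right.

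\emph{The support.} The substitutions $\phi_y$ preserve $\bI_{A'}$. So the proof of Proposition \ref{prop:rigid} applies, with $D(\bI)$ in place of $D$ in \eqref{eq:basechange}, once we check that $\sigma(g\circ\phi_y)\equiv\sigma(g)$ modulo $(Q')^c$. Only the factor $\Ad(t^\mu)$ in $\sigma$ is new. Write $\psi_y(t)=tu(t)$, so that $u\equiv1$ modulo $(Q')^c$. For any loop $h$,
\[
\Ad(t^\mu)(h\circ\psi_y)=\Ad(u^{-\mu})\bigl((\Ad(t^\mu)h)\circ\psi_y\bigr).
\]
Take $h=\Ad(\dot w)\tau\Fr(g)$, so that $\Ad(t^\mu)h$ lies in $\bI$. Then the right side is congruent to $\Ad(t^\mu)h$ modulo $(Q')^c$, as required.
\end{proof}

\begin{prop}\label{prop:iwahori}
$H^n(I,M^*)$ is finite-dimensional for all $n$ and all irreducible discrete $kI$-modules $M$.
\end{prop}
\begin{proof}
Modulo a normal pro-$p$ subgroup, $I$ is a finite subgroup of $T^f$. So $M$ extends to a character of $\bI^f$. The Moy--Prasad filtration at the barycentre of the alcove exhibits $\bI^f$ as an inverse limit of smooth connected algebraic groups on which $\rho$ acts. As in \eqref{eq:shapiro}, Lang's theorem gives
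\[
H^n(I,M^*)=H^n(\bI^f,M^*\otimes k[\bI^f]).
\]

Put $R=k[G^f]$. For a finitely generated $R$-module $E$ that is equivariant for $B^f\times B^f$, put
\[
h^n(E)=\dim H^n(\bI^f,M^*\otimes k[\bK^f]\otimes_RE),
\]
where $\bI^f$ acts on $E$ through $g\mapsto(g,\rho(g))$. Since $k[\bK^f]$ is flat over $R$, short exact sequences give long exact sequences. As $k[\bI^f]=k[\bK^f]\otimes_Rk[B^f]$, it suffices to show that $h^n(E)$ is always finite.

By Lemma \ref{lem:iwahori}, this holds when $E=R\otimes V$ with $V$ a finite-dimensional $B^f\times B^f$-module. Every $E$ is a quotient of such a module. If $E$ is projective over $R$, apply this to its $R$-dual and dualise. We get an exact sequence $0\to E\to R\otimes V\to E'\to0$ with $E'$ projective over $R$. So $h^n(E)\leq h^{n-1}(E')+h^n(R\otimes V)$, which is finite by induction on $n$.

In general, $E$ has finite projective dimension, since $R$ is regular. An exact sequence $0\to E''\to R\otimes V\to E\to0$ gives $h^n(E)\leq h^n(R\otimes V)+h^{n+1}(E'')$. We conclude by induction on the projective dimension.
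\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
The group $H$ is a product of Weil restrictions, along unramified extensions, of absolutely simple groups as above. So $U$ is commensurable with a finite product of groups $I$. By Proposition \ref{prop:iwahori} and the K\"unneth formula, this product satisfies the hypothesis of Lemma \ref{lem:criterion}.
\end{proof}

\section{Examples}\label{sec:examples}

\begin{example}
Let $U$ be the kernel of $\SL_2(\F_p\ps t)\to\SL_2(\F_p)$. By Theorem \ref{thm:A}, it is a linear pro-$p$ group of type $\FP_\infty$. Each of its open subgroups contains $(\Z/p)^{\mathbb N}$ in a root subgroup and $\Z_p^{\mathbb N}$ in the diagonal torus. By contrast, an abstract linear group of type $\FP_\infty$ has a bound on the orders of its finite subgroups \cite{Kropholler}.
\end{example}

\begin{example}
Theorem \ref{thm:A} fails for tori and for some adjoint groups. The group $\F_q\ps t^\times$ has an infinite elementary abelian quotient, obtained by factoring out the $p$th powers. The determinant maps $\operatorname{PGL}_p(\F_q\ps t)$ onto this quotient. So neither group has type $\FP_1$.
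\end{example}

\begin{example}\label{ex:adelic}
Let $\ell\neq p$ be a prime, and let $\mathcal O$ be as in Theorem \ref{thm:C}. Infinitely many places satisfy $q_v\equiv1$ modulo $\ell$, and for these $H^3(\SL_2(\F_{q_v}),\F_\ell)\neq0$. So $H^3(\SL_2(\hat{\mathcal O}),\F_\ell)$ is infinite. The group $\SL_2(\hat{\mathcal O})$ thus has type $\PFP_\infty$ over $\Z_p$, but does not have type $\FP_3$ over $\Z_\ell$ or over $\hat\Z$.
\end{example}

Two kinds of simply connected groups remain.

\begin{question}
Does Theorem \ref{thm:A} hold for groups that split only over a ramified extension, and for type $G_2$ in characteristics $2$ and $3$?
\end{question}

For $G_2$ it would be enough to extend Theorem \ref{thm:quoted}(i). The ramified case seems to need an analogue of Theorem \ref{thm:PW} for twisted arc groups. Finally, the substitutions $\phi_y$ suggest looking at the group of coordinate changes itself.

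\begin{question}
Does the Nottingham group have type $\FP_\infty$?
\end{question}

\end{document}
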